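\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathbb H}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\sN}{\mathcal N}
\newcommand{\sR}{\mathcal R}
\newcommand{\sT}{\mathsf T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cG}{\check G}
\newcommand{\cT}{\check T}
\newcommand{\cg}{\check{\mathfrak g}}
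\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Res}{\operatorname{Res}}

\title[Multiplicative motivic decomposition]{Multiplicative motivic decomposition for Hitchin systems of semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every complex semisimple group, we decompose the relative Chow motive of the full-flag parabolic Hitchin system over its entire base. The decomposition lifts the decomposition theorem, satisfies hard Lefschetz, and is compatible with cup product. The same holds for the unramified Hitchin system over the elliptic locus. The grading operator is the commutator of a theta divisor with a Hecke operator. We prove its Leibniz rule by using the derived Satake equivalence to convert it into Kashiwara--Vergne equations for the dual group.
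\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Perverse filtrations and Beauville decompositions}

The $P=W$ conjecture of de Cataldo, Hausel and Migliorini \cite{dCHM12} implies that the perverse filtration of a Hitchin map respects cup product. For $\mathrm{GL}_n$ it was proved in \cite{MS24,HMMS,MSY23}. For $\mathrm{SL}_n$, Wen \cite{Wen26} and Larsen \cite{Lar26} obtained multiplicativity theorems from the Fourier transform of compactified Pryms and the endoscopic correspondence. The preprint \cite{OAI26} treats $P=W$ for $\mathrm{SL}_n$ in composite rank, and Su \cite{Su26} treats all reductive groups on punctured curves.

These cohomological results are expected to come from a finer structure on algebraic cycles, modelled on the theorems of Beauville, Deninger--Murre and K\"unnemann for abelian schemes \cite{Bea86,DM91,Ku93}. Let $\pi:X\to B$ be a proper morphism from a smooth Deligne--Mumford stack to a smooth variety, with fibers of dimension $n$. Let $\fh(X)=\pi_*\Q$ be its relative Chow motive \cite{CH00}, viewed in the category of rational motives over $B$ \cite{CD19}. Writing $\langle j\rangle=(j)[2j]$, we have
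\[
 \Hom\bigl(\fh(X)^{\otimes k},\fh(X)\langle j\rangle\bigr)=\CH_{\dim X-j}(X_B^{k+1})_\Q,
\]
where $X^{k+1}_B$ is the fiber power. The cup product is the class of the small diagonal in $X_B^3$.

\begin{definition}\label{def}
A \emph{multiplicative Beauville decomposition} with Lefschetz class $\Theta\in\CH^1(X)_\Q$ is a decomposition $\fh(X)=\bigoplus_{i=0}^{2n}\fh_i$ with the following properties.
\begin{enumerate}
\item[(a)] The realization of $\fh_i$ is ${}^p\mathcal H^{i+\dim B}(R\pi_*\Q)[-i-\dim B]$.
\item[(b)] The cup product maps $\fh_i\otimes\fh_j$ to $\fh_{i+j}$.
\item[(c)] The class $\Theta$ maps $\fh_i$ to $\fh_{i+2}\langle1\rangle$, and $\Theta^k:\fh_{n-k}\to\fh_{n+k}\langle k\rangle$ is an isomorphism.
\end{enumerate}
\end{definition}

Property (b) asks for a multiplicative \emph{splitting} of the perverse filtration, relative to the base and modulo rational equivalence. It can fail for compactified Jacobian fibrations whose perverse filtration is multiplicative \cite{BMSY}. For the $\mathrm{GL}_n$ Hitchin system, Maulik, Shen and Yin constructed a decomposition satisfying (a), and they record (b) and motivic hard Lefschetz as conjectures \cite[Theorem~0.1 and Remark~0.3]{MSY24}. For other recent work on multiplicative decompositions, see \cite{BFIM26,DQ26}.

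\subsection{The Hitchin system of a semisimple group}

Let $G$ be a connected complex semisimple group of rank $r$, with maximal torus $T$, Weyl group $W$ and $\nu$ positive roots. Let $\Sigma$ be a smooth projective curve of genus $g$, and let $D\geq0$ be a divisor with $2g-2+\deg D>0$. Put
\[
 n=(g-1)\dim G+\nu\deg D,\qquad \Theta=-c_1\bigl(\det R\Gamma(\Sigma,\ad E)\bigr),
\]
where $E$ is the universal bundle. We exclude the trivial case $n=0$. Our $G$-bundles may be twisted by a fixed class in $H^2(\Sigma,Z(G))$. For $\mathrm{SL}_N$ this means that the fixed determinant is arbitrary.

Suppose first that $D$ is reduced and nonempty. Choose parabolic weights for Borel reductions along $D$ such that semistability equals stability. For $\lambda\in\ft^D$, let $\pi_\lambda:M_\lambda\to B_\lambda$ be the Hitchin map of the stack of stable parabolic $G$-Higgs bundles with residue eigenvalues $\lambda$. The case $\lambda=0$ is the strongly parabolic system.

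\begin{theorem}[Theorem~\ref{thm:parabolic}]\label{thm:A}
For every $G$ and every $\lambda$, the motive $\fh(M_\lambda)$ has a multiplicative Beauville decomposition with Lefschetz class $\Theta$ over the entire base $B_\lambda$.
\end{theorem}

In particular, the Chow ring of $M_\lambda$ is bigraded. The cohomology rings of $M_\lambda$ and of all its Hitchin fibers have compatible multiplicative gradings which split the perverse filtration.

For arbitrary $D$, let $B$ be the open subset of the $K_\Sigma(D)$-twisted Hitchin base on which the Higgs field is elliptic and is regular semisimple at the points of $D$. Elliptic means that, at the generic point of $\Sigma$, it is regular semisimple with anisotropic centralizer. Let $\pi:X\to B$ be the Hitchin fibration over $B$.

\begin{theorem}[Theorem~\ref{thm:elliptic}]\label{thm:B}
The motive $\fh(X)$ has a multiplicative Beauville decomposition with Lefschetz class $\Theta$.
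\end{theorem}

For $D=0$ this is the elliptic locus of the canonical Hitchin system. Both theorems include all endoscopic summands, so for $\mathrm{SL}_N$ they cover the variant part studied in \cite{Wen26,Lar26}.

We do not obtain the unramified system over its entire base. The parabolic reduction used in \cite{HMMS,MSY24,Wen26} realizes that motive as a direct summand of a parabolic one, but not as a subalgebra.

\subsection{Hecke operators and the Kashiwara--Vergne equations}

The proof uses neither a Poincar\'e sheaf nor a support theorem. Let $\cG$ be the adjoint form of the dual group. Each class function $b$ on $\cG$ gives a Hecke operator on $\fh(X)$, depending on a point of $\Sigma$. We take for $b$ an approximation of $\frac12(\log\gamma,\log\gamma)$ and integrate over $\Sigma$. This gives an operator $f$ of degree $-1$. The main step is to show that
\begin{equation}\label{eq:h}
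 h=[\Theta,f]+n
\end{equation}
is a derivation. The summands $\fh_i$ are its eigenspaces.

The failure of the Leibniz rule is a cycle on the space of triples of Higgs bundles which agree away from one point. We construct a cycle on this space for every invariant function on $\cG\times\cG$, that is, on the character variety of a pair of pants. The construction intersects two cycles of closed paths in the affine Grassmannian and localizes the intersection by means of the Higgs field. In these terms the Leibniz rule becomes the pair of equations of Kashiwara and Vergne \cite{KV78}. We solve the first equation along the whole locus that is needed, and the second at any finite set of points. This suffices, because the ideal generated by Goldman brackets gives negligible cycles.

Several ingredients come from earlier work. The construction of an $\mathfrak{sl}_2$-triple from a theta divisor and modifications along the curve appears in Polishchuk \cite{Pol07} and Hausel--Mellit--Minets--Schiffmann \cite{HMMS}. Su \cite{Su26} constructs a cohomological triple for general $G$, and Hecke actions on Hitchin complexes go back to Yun \cite{Yun11}. Evaluating planar diagrams on configurations in the affine Grassmannian is an idea of Fontaine--Kamnitzer--Kuperberg \cite{FKK13}. Our solution of the Kashiwara--Vergne equations adapts the symplectic method of Vergne and Alekseev--Meinrenken \cite{Ver99,AM02} to nontrivial local systems.

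\subsection{Organization of the paper}

Section~2 constructs the local Hecke classes. Section~3 proves the vanishing for Goldman brackets, solves the Kashiwara--Vergne equations, and deduces a local Leibniz rule. Section~4 passes to the curve and proves the two theorems.

\section{Hecke classes and the dual group}

In Sections~2 and~3, Chow groups have complex coefficients. Equivariant Chow groups are those of \cite{EG98}.

\subsection{Localized Gysin maps}

Let $E$ be a vector bundle on a scheme $Z$ and let $\sigma:E\to\sO_Z$ be a homomorphism. Write $Z(\sigma)\subset Z$ for its vanishing locus, and $E(\sigma)\subset E$ for the zero locus of $\sigma$ as a function on $E$. Kiem and Li \cite[Section~2]{KL13} refine the Gysin map $0_E^!$ to a map
\[
 0^!_\sigma:\CH_k(E(\sigma))\longrightarrow\CH_{k-\operatorname{rk}E}(Z(\sigma)).
\]
If $\zeta$ is a cycle on a subbundle $F\subset E$ killed by $\sigma$, then
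\begin{equation}\label{eq:KL}
 0^!_\sigma\zeta=(-1)^{\operatorname{rk}E/F}\,e\bigl((E/F)^\vee,\sigma\bigr)\cap0^!_F\zeta,
\end{equation}
where $e(-,\sigma)$ is the localized Euler class. Every integral cycle takes this form after a blow-up of its image in $Z$. The map $0^!_\sigma$ commutes with proper pushforward, flat and Gysin pullback, and intersection with pseudo-divisors.

\begin{lemma}\label{lem:gysin}
Let $E=E'\oplus E''$ and $\sigma=\sigma'+\sigma''$.
\begin{enumerate}
\item[(i)] For cycles on $E'(\sigma')\times_ZE''(\sigma'')$ we have $0^!_\sigma=0^!_{\sigma''}\circ0^!_{\sigma'}$.
\item[(ii)] For cycles on $E(\sigma)$ we have $0^!_\sigma=0^!_{\sigma''}\circ0^!_{E'}$ in $\CH_*(Z(\sigma''))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), blow up so that the cycle lies in a subbundle $F'\oplus F''$ killed by $\sigma$. Then use \eqref{eq:KL} and the multiplicativity of localized Euler classes.

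For (ii), transport the cycle by $(v',v'')\mapsto(t^{-1}v',v'')$ and take its closure over $t\in\A^1$. It lies in the kernel of $t\sigma'+\sigma''$. Both sides of (ii) define classes on $Z(\sigma'')\times\A^1$. These agree at $t=0$ by (i), and hence at $t=1$.
\end{proof}

\subsection{Paths in the affine Grassmannian}

Put $O=\CC[[z]]$ and $\HH=G(O)\rtimes\Gm$, where $\Gm$ rotates the disc. Let $\delta\in\CH^1_{\HH}(\mathrm{pt})$ be the class of the cotangent line at the origin. Let $\Gr$ be the neutral component of the affine Grassmannian, with unit point $E_0$.

A \emph{word} $w$ is a finite sequence of $\HH$-equivariant Bott--Samelson varieties over $\Gr$. Their twisted product $P_w$ is smooth and projective. We regard its points as paths of modifications starting at $E_0$, and write $m:P_w\to\Gr$ for the end point. Words form a graded monoidal category under concatenation, with
\[
 \Hom^j(w,w')=\CH^{\HH}_{\dim P_w-j}(P_w\times_{\Gr}P_{w'}).
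\]
These fiber products are paved by affine spaces, by the paving of convolution fibers \cite{dCHL18}. Hence the cycle class map identifies $\Hom^j(w,w')$ with $\operatorname{Ext}^{2j}_{\HH}(m_*\CC,m_*\CC)$.

Adjoin Tate twists and direct summands to this category. By the decomposition theorem, it then contains the Satake sheaf of every representation $V$ of $\cG$. We denote this object by $V$ as well.

\begin{theorem}[{\cite[Theorems~2 and~5]{BF08}}]\label{thm:BF}
Let $U_\delta$ be the graded $\CC[\delta]$-algebra generated by $\cg$ with relations $xy-yx=\delta[x,y]$. Then
\[
 \Hom^\bullet(V,V')=\bigl(U_\delta\otimes\Hom_\CC(V,V')\bigr)^{\cG}.
\]
Let $e_a$ be a basis of $\cg$, with images $x_a\in U_\delta$. For a morphism $u$, the morphism $u\otimes1_{V''}$ is the evident one, and $1_{V''}\otimes u$ is obtained by substituting $x_a+\delta e_a|_{V''}$ for $x_a$. The identification of $\CH_{\HH}^*(\mathrm{pt})$ with the center of $U_\delta$ is the Harish-Chandra isomorphism.
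\end{theorem}

In degree zero this is the geometric Satake equivalence \cite{MV07}, which is defined over $\Q$.

For a modification from $E$ to $E'$, let $\Lambda$ be the first Chern class of the relative determinant of the adjoint bundles. We choose the sign so that $\Lambda=\Theta(E')-\Theta(E)$ on a curve. Summing over affine roots shows that its weight at the fixed point $z^\lambda\in\Gr$ is
\begin{equation}\label{eq:weight}
 \pm(\lambda,x)+\tfrac12\delta(\lambda,\lambda),\qquad x\in\ft,
\end{equation}
where $(\ ,\ )$ is a nonzero rational multiple of the Killing form. Give $\cg$ the corresponding invariant form, and take the $e_a$ orthonormal.

By \eqref{eq:weight}, $\delta\Lambda$ is the difference between the values of the characteristic class $\frac12(x,x)$ on $E'$ and on $E$. Theorem~\ref{thm:BF} therefore shows that, on $V_1\otimes\cdots\otimes V_k$, the class $\Lambda$ of the $i$-th step acts by
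\begin{equation}\label{eq:Lambda}
 \Lambda_i=\sum_a\Bigl(x_a+\delta\sum_{j<i}e_a^{(j)}+\frac\delta2e_a^{(i)}\Bigr)e_a^{(i)}.
\end{equation}

\subsection{The localized pairing}

Let $S=\fg(O)\,dz$, truncated modulo a sufficiently high power of $z$ in each calculation. Set
\[
 \sZ_k=\{(\varphi,E_1,\dots,E_k)\in S\times\Gr^k:\ \varphi\text{ is regular on every }E_j\}.
\]
Here ``regular'' means ``without pole''. Let $\sA_k^j$ be the limit of the groups $\CH^{\HH}_{\dim S-j}$ of the bounded parts of $\sZ_k$. The degree $j$ may be negative.

Since $[S/\HH]$ is smooth, an element of $\sA_k$ is a bivariant class for $\sZ_k\to S$. It can thus be applied to any family of Higgs bundles on the disc. In particular it can be applied to $(E_j,\varphi)$, after which $E_j$ is forgotten. We call this \emph{substitution}.

Substitution makes $\sA_1$ a ring. For $\tau\in\sA_1$ and $\zeta\in\sA_2$, write $\tau*_j\zeta$ for the substitution of $\tau$ into $\zeta$ at $E_j$, where $j=1,2$. Write $\tau*_0\zeta$ for the substitution of $\zeta$ into $\tau$. Let $\mu\in\sA_2^0$ be the class of $\{E_1=E_2=E_0\}$.

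Consider a word $w=w_1\cdots w_{k+1}$. A path in $P=P_w$ has $k$ \emph{marked vertices} $E_1,\dots,E_k$, where $E_j$ lies between $w_j$ and $w_{j+1}$. Let $Y=m^{-1}(E_0)$ be the space of closed paths. The residue pairing identifies $\fg(O)dz$ with $T^*_{E_0}\Gr$. So on $S\times Y$ there is an $\HH$-invariant homomorphism
\[
 \sigma=\Res\bigl(\varphi,dm(-)\bigr):T_P\longrightarrow\sO.
\]
An element $\xi\in\ad(E_j)(O)$ acts on the part of the path after $E_j$. On the resulting tangent vector, $\sigma$ takes the value $\Res(\varphi,\xi)$. Thus $\sigma=0$ forces $\varphi$ to be regular on each $E_j$, and $Z(\sigma)$ maps properly to $\sZ_k$.

Morphisms $\alpha:1\to w$ and $\beta:w\to1$ are classes on $Y$. Specialize $S\times\alpha\times\beta$ to the normal cone of the diagonal in $Y\times Y$. This cone lies in $\ker dm\subset T_P$. We may therefore apply $0_\sigma^!$ and push forward, obtaining
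\[
 \langle\alpha,\beta\rangle\in\sA_k^{\deg\alpha+\deg\beta}.
\]

\begin{proposition}\label{prop:pairing}
\leavevmode
\begin{enumerate}
\item[(i)] Let $u:w\to w'$ be induced by a morphism $w_i\to w_i'$ of any degree. For $\alpha:1\to w$ and $\beta:w'\to1$, we have $\langle u\alpha,\beta\rangle=\langle\alpha,\beta u\rangle$.
\item[(ii)] Insert a second marked word $w_0$, with morphisms $\alpha_0:1\to w_0$ and $\beta_0:w_0\to1$, at the vertex $E_j$. Then
\[
 \bigl\langle(1\otimes\alpha_0\otimes1)\alpha,\ \beta(1\otimes\beta_0\otimes1)\bigr\rangle
\]
is the substitution of $\langle\alpha_0,\beta_0\rangle$ into $\langle\alpha,\beta\rangle$ at $E_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $(p_1,p_2,p_2',p_3')$ denote a point of $\Pi=P\times P\times P'\times P'$, over $S$. The class $\alpha\times u\times\beta$ is supported on the locus $Z$ where $p_1$ and $p_3'$ are closed, and $p_2$ and $p_2'$ have the same marked vertices and end point.

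Choose locally a function $F$ on $S\times\Gr$ which vanishes at $E_0$ and has differential $\varphi$ there. The function
\[
 \widetilde F=F(m(p_1))-F(m(p_2))+F(m(p_2'))-F(m(p_3'))
\]
vanishes on $Z$ and on the double diagonal $\Delta\times\Delta'$. Hence the specialization of $\alpha\times u\times\beta$ to the normal bundle of $\Delta\times\Delta'$ lies in the kernel of $\sigma+\sigma'$. Applying $0^!_{\sigma+\sigma'}$ gives a class $c\in\sA_k$.

Now deform $\Pi$ to this normal bundle, with parameter $t$. In the family, perform three operations:
\begin{itemize}
\item intersect with the strict transform of $\Delta\times P'\times P'$;
\item specialize to the normal cone of $\Delta\times\Delta'\times\A^1$;
\item apply $0^!_{\sigma'}$.
\end{itemize}
The last operation is defined. Indeed, $\widetilde F/t$ vanishes on the strict transform of $Z$, and its restriction to that of $\Delta\times P'\times P'$ has linear part $\sigma'$.

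The result is a class on a constant family over $\A^1$. At $t=1$ it pushes forward to $\langle u\alpha,\beta\rangle$. At $t=0$ it pushes forward to $c$, by Lemma~\ref{lem:gysin}(ii). Exchanging the two diagonals gives $c=\langle\alpha,\beta u\rangle$.

(ii) Every equivariant class on the closed path space $Y_0$ is a combination of pushforwards of Chern classes from $\HH$-varieties proper over $Y_0$. Our operations commute with pushforwards and Chern classes. We may therefore compute with the fundamental classes of two such varieties in place of $\alpha_0$ and $\beta_0$.

Let $P^+$ be the new path space. Let $Y^+$ be the locus where the old path and the inserted path are both closed. Choose locally a trivialization of $E_j$, and a section of $G(\CC((z)))\to\Gr$ taking the unit to the identity. Near $Y^+$, these identify $P^+$ with $P\times P_0$, and the two new cycles with $\alpha\times\alpha_0$ and $\beta\times\beta_0$.

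The resulting splitting $T_{P^+}=T_P\oplus T_{P_0}$ along $Y^+$ depends only on first derivatives of these choices, which form an affine bundle. After pulling back to that bundle, the normal cone is the product of the cone for $(\alpha,\beta)$ and the cone for $(\alpha_0,\beta_0)$.

The new cosection is $\sigma+\sigma''$, where $\sigma$ is the cosection of $P$. The summand $\sigma''$ factors through the differential of the end point of $P_0$, so it kills the second cone. On $Z(\sigma)$ the field $\varphi$ is regular on $E_j$, and there $\sigma''$ is the cosection of $P_0$ for $(E_j,\varphi)$. Now apply Lemma~\ref{lem:gysin}(i).
\end{proof}

\subsection{Functions on the dual group}

Take $w=V_1\otimes V_2\otimes V_3$. Morphisms $\alpha,\beta$ of degree zero define the function
\[
 \phi(g_1,g_2,g_3)=\beta\,(g_1\otimes g_2\otimes g_3)\,\alpha
\]
on $\cG\backslash\cG^3/\cG$. Put
\[
 \gamma_1=g_2^{-1}g_1,\qquad\gamma_2=g_3^{-1}g_2,\qquad\gamma_0=\gamma_2\gamma_1.
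\]
In the coordinates $(\gamma_1,\gamma_2)$, such functions form the ring $\sR=\sO(\cG^2)^{\cG}$. By the Peter--Weyl theorem and Proposition~\ref{prop:pairing}(i), the class $\langle\alpha,\beta\rangle$ depends only on $\phi$. This defines a linear map
\[
 \Phi:\sR\longrightarrow\sA_2^0,\qquad\Phi(1)=\mu.
\]

Next allow $\alpha=\sum_ax_a\alpha^a$ to be linear in the $x_a$, and put $\xi=\sum_ae_a\,\beta(g_1\otimes g_2\otimes g_3)\alpha^a$. In the same way we obtain a class $\Psi(\xi)\in\sA_2^1$ for every equivariant map $\xi:\cG^2\to\cg$.

Finally, using one marked vertex, we obtain a class $\sT_b\in\sA_1^0$ for every $b\in\sO(\cG)^{\cG}$. If $b$ is the character of $V$, then $\sT_b$ pairs the coevaluation of $V$ with the evaluation. Proposition~\ref{prop:pairing}(ii) and Theorem~\ref{thm:BF} show that $b\mapsto\sT_b$ is a ring homomorphism, and that
\begin{equation}\label{eq:module}
\begin{aligned}
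 \sT_b*_j\Phi(\phi)&=\Phi(b(\gamma_j)\phi)&&(j=0,1,2),\\
 \sT_b*_j\Psi(\xi)&=\Psi(b(\gamma_j)\xi)&&(j=1,2),\\
 \sT_b*_0\Psi(\xi)&=\Psi(b(\gamma_0)\xi)+\delta\,\Phi\bigl((\nabla b(\gamma_0),\xi)\bigr).
\end{aligned}
\end{equation}
Here $\nabla b:\cG\to\cg$ is the gradient. Below, $\dv$ denotes divergence with respect to Haar measure, and $[\gamma_1\zeta]$ is the vector field $\dot\gamma_1=\gamma_1\zeta$, $\dot\gamma_2=0$.

\begin{lemma}\label{lem:relations}
For an equivariant map $\xi$, put $\zeta=(1-\Ad\gamma_1^{-1})\xi$. Then
\[
 \Psi(\zeta)=-\delta\,\Phi(\dv[\gamma_1\zeta]),\qquad\Psi\bigl((1-\Ad\gamma_0^{-1})\xi\bigr)=0.
\]
\end{lemma}

\begin{proof}
Define $\Psi'$ like $\Psi$, but with $\beta$ rather than $\alpha$ linear in the $x_a$. Fix $i\in\{1,2,3\}$. Every $\xi$ has the form $\sum_ae_a\,\beta(g_1\otimes g_2\otimes g_3)u^a\alpha$, where $\alpha,\beta$ have degree zero and $u=\sum_ax_au^a$ is a morphism of the $i$-th factor. Indeed, one may take for $u$ the contraction $\cg\otimes V_i\to V_i$.

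Invariance of $u$ shows that moving $u^a$ past $g_i$ replaces $\xi$ by $\Ad(g_i)\xi$. By Theorem~\ref{thm:BF}, the equality $\langle u\alpha,\beta\rangle=\langle\alpha,\beta u\rangle$ reads
\[
 \Psi(\xi)-\Psi'(\Ad(g_i)\xi)=-\delta\,\Phi(\dv v_i).
\]
Here $v_i$ is the vector field with $\dot g_j=g_j\xi-g_i\xi g_i^{-1}g_j$ for $j<i$ and $\dot g_j=0$ for $j\geq i$.

For $i=1$ we obtain $\Psi'(\eta)=\Psi(\Ad(g_1^{-1})\eta)$. The case $i=2$ is then the first formula. The field $v_3$ is the difference of a simultaneous right translation and a simultaneous left translation, both by equivariant maps. Each has divergence zero because $\cg$ is unimodular. This gives the second formula.
\end{proof}

Let $S^{\rm rs}\subset S$ be the locus where $\varphi(0)$ is regular semisimple. Over its standard $W$-cover, $\sZ_1$ is a disjoint union of sections $[z^\lambda]$, indexed by the coroot lattice $X^*(\cT)$.

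\begin{lemma}\label{lem:rs}
If $b|_{\cT}=\sum_\lambda b_\lambda t^\lambda$, then $\sT_b$ restricts to $\sum_\lambda b_\lambda[z^\lambda]$ over this cover.
\end{lemma}

\begin{proof}
Let $b$ be the character of $V$, and restrict $T$-equivariantly to a regular $\varphi\in\ft\,dz$. Then $\sT_b=\sum_\lambda n_\lambda[z^\lambda]$ for some numbers $n_\lambda$. Its image in $\CH_0^T(\Gr)$ is the ordinary intersection product of coevaluation and evaluation.

Pairing this product with $c\in H_T^*(\Gr)$ gives the trace of $c$ on the equivariant cohomology of the Satake sheaf. By the weight decomposition of \cite{MV07}, this trace is $\sum_\lambda\dim V_\lambda\cdot c|_{z^\lambda}$. The localization theorem gives $n_\lambda=\dim V_\lambda$.
\end{proof}

\section{Goldman brackets and the local Leibniz rule}

Let $\fm\subset\sO(\cG)^{\cG}$ be the ideal of the finite set of semisimple classes of order dividing $|W|$. Let $\fb\subset\sR$ be the ideal generated by the $b(\gamma_j)$, for $b\in\fm$ and $j=0,1,2$.

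\subsection{The ideal of Goldman brackets}

For $\phi\in\sR$, let $R_i\phi$ and $L_i\phi$ be its $\cg$-valued derivatives under right and left translation of $g_i$. Define
\begin{equation}\label{eq:bracket}
 \{\phi',\phi\}=\sum_{i<j}\bigl((R_i\phi',R_j\phi)-(L_i\phi',L_j\phi)\bigr).
\end{equation}
A point of $\cG^3$ gives a local system $\rho$ on the graph with two vertices and three edges. The triple $(R_i\phi)$ is a $1$-cycle with coefficients in $\cg_\rho$, and it represents $d\phi$. Formula \eqref{eq:bracket} is the intersection number of two such cycles on the pair of pants which thickens the graph. It is therefore Goldman's bracket \cite{Gol86}. Let $J\subset\sR$ be the ideal generated by all brackets.

\begin{proposition}\label{prop:J}
We have $\Phi(J)\subset\delta\,\sA_2^{-1}$.
\end{proposition}

\begin{proof}
The pairing is defined in the same way on the Beilinson--Drinfeld Grassmannian, where the steps of a path take place at moving points $z_0,z_1,\ldots\in\A^1$. It commutes with Gysin restriction to diagonals.

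At distinct points we can form exterior products of morphisms of degree zero. Extend such a product across the diagonals, and apply the idempotents which cut out the Satake sheaves. We call the result a \emph{fusion}. Its restriction to the origin is the tensor product of the given morphisms. Indeed, this holds in cohomology by \cite{MV07}, and the cycle class map is injective at the origin.

Represent $\phi$ on $V_1\otimes V_2\otimes V_3$ at $z_0$, and $\phi'$ on $V_1'\otimes V_2'\otimes V_3'$ at $z_1$. Let $\alpha,\beta$ be fusions on the word $(V_1V_1')(V_2V_2')(V_3V_3')$. Let $\mathcal L$ be the product of the determinant lines of the three steps at $z_0$.

On closed paths, $\mathcal L$ is canonically trivial away from $\Delta=\{z_0=z_1\}$, because there the steps at $z_0$ close up by themselves. Thus $\mathcal L$ is a pseudo-divisor supported over $\Delta$. We may apply it to $\langle\alpha,\beta\rangle$ through either argument, which gives
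\begin{equation}\label{eq:slide}
 \langle\mathcal L\cdot\alpha,\ \beta|_\Delta\rangle=\langle\alpha|_\Delta,\ \mathcal L\cdot\beta\rangle\qquad\text{over }\Delta.
\end{equation}

The self-intersection formula gives $\pm\delta\,(\mathcal L\cdot\alpha)=c_1(\mathcal L)\cap\alpha|_\Delta$. Sum \eqref{eq:Lambda} over the three steps at $z_0$. The terms involving only the $V_j$ vanish by invariance of the tensor representing $\phi$. What remains is $\delta\,\Omega\alpha|_\Delta$, where
\[
 \Omega=\sum_{i<j}\sum_ae_a|_{V_i'}\otimes e_a|_{V_j}.
\]
The morphism spaces have no $\delta$-torsion. Hence $\mathcal L\cdot\alpha=\pm\Omega\alpha|_\Delta$, and likewise $\mathcal L\cdot\beta=\pm\beta|_\Delta\Omega$ with the same sign. The functions attached to the two sides of \eqref{eq:slide} therefore differ by $\pm\{\phi',\phi\}$.

Now add steps representing a third function $\phi''$ at a point $z_2\neq z_0,z_1$. The argument for \eqref{eq:slide} is unchanged. Extend both sides by fusion over the plane with coordinates $(z_0,z_2)$. Their difference vanishes where $z_0\neq z_2$, so it is pushed forward from the diagonal. Its restriction to the origin is therefore divisible by $\delta$. That restriction is $\pm\Phi(\{\phi',\phi\}\phi'')$.
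\end{proof}

\begin{lemma}\label{lem:finite}
The ideal $J+\fb$ has finitely many zeros in $\operatorname{Spec}\sR$.
\end{lemma}

\begin{proof}
Let $\rho$ be a zero, represented by a closed orbit with stabilizer $C$. Put $\mathfrak l=\cg^{C}$, a local system on the pair of pants with a nondegenerate invariant form. By Luna's slice theorem, $H^1(\mathfrak l)$ is the tangent space to the stratum of closed orbits with stabilizer conjugate to $C$. The differentials of invariant functions span its dual $H_1(\mathfrak l)$.

Since $J$ vanishes at $\rho$, the intersection form on $H_1(\mathfrak l)$ is zero. By Poincar\'e--Lefschetz duality, $H^1(\mathfrak l)$ injects into the cohomology of the boundary. Thus $\rho$ is isolated among the points of its stratum with the same three boundary conjugacy classes. There are finitely many strata, and $\fb$ permits only finitely many conjugacy classes.
\end{proof}

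\subsection{The Kashiwara--Vergne equations}

Near the zeros of $\fm$, define an analytic class function by
\[
 \widehat Q(se^y)=\tfrac12(y,y),\qquad s\in\cT,\quad s^{|W|}=1,\quad y\in\operatorname{Lie}\cT\text{ small}.
\]
Its $\fm$-adic expansion is defined over $\Q$. Put $\ell=\nabla\widehat Q$, and let $\nabla^2$ be the Laplacian of $\cG$. If $y$ lies in the centralizer of $s$ and has small eigenvalues, then $\ell(ase^ya^{-1})=\Ad(a)y$.

Given equivariant maps $\xi_0,\xi_1$, put $\zeta_j=(1-\Ad\gamma_j^{-1})\xi_j$ and consider the vector field
\[
 v:\qquad\dot\gamma_1=\gamma_1(\ell(\gamma_1)+\zeta_1),\qquad\dot\gamma_2=\gamma_2\,\ell(\gamma_2).
\]
The equations to be solved are
\begin{gather}
 \ell(\gamma_0)-\ell(\gamma_1)-\Ad(\gamma_1^{-1})\ell(\gamma_2)=\zeta_1-\zeta_0,\label{eq:KV1}\\
 \psi:=\dv v-\tfrac12\sum_{j=0}^2\nabla^2\widehat Q(\gamma_j)-\tfrac12\dim G=0.\label{eq:KV2}
\end{gather}
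The first says that $v$ also moves $\gamma_0$ by $\ell(\gamma_0)$, up to conjugation.

\begin{proposition}\label{prop:KV}
Near each zero of $\fb$, equations \eqref{eq:KV1} and \eqref{eq:KV2} have a common analytic solution. Consequently, for each $k$, equation \eqref{eq:KV1} has a $\fb$-adic solution for which $\psi\in J+\fb^k$.
\end{proposition}

\begin{proof}
Let $\rho$ be a closed orbit over a zero of $\fb$, and put $\gamma_3=\gamma_0^{-1}$. Let $s_je^{N_j}$ be the Jordan decomposition of $\gamma_j$ at $\rho$, for $j=1,2,3$. Let $C_j$ be the centralizer of $s_j$.

Consider the tuples $(a_j,y_j)\in\prod_j(\cG\times\operatorname{Lie}C_j)$, and put $\gamma_j=a_js_je^{y_j}a_j^{-1}$. Let $\mathcal U$ be the open set where the $y_j$ have small eigenvalues and $\gamma_3\gamma_2\gamma_1$ has eigenvalues near $1$. It is a principal $\prod_jC_j$-bundle over an invariant open subset of $\cG^3$.

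The space $\mathcal U$ is an extended moduli space \cite{Jef94}. It is symplectic, and $K=\cG\times\prod_jC_j$ acts on it with moment map
\[
 \mathsf m=\bigl(\log(\gamma_3\gamma_2\gamma_1),-y_1,-y_2,-y_3\bigr).
\]
Its reductions at $\log(\gamma_3\gamma_2\gamma_1)=0$ are the character varieties with fixed boundary classes, with their usual symplectic forms. It is obtained from three doubles by the cross-section, fusion and exponential constructions of \cite{AMM98}; see \cite{Boa07} for the complex setting.

The point $\rho$ determines a closed $K$-orbit in $\mathcal U$, through a point $o$ with $y_j=N_j$. The functional $\mathsf m(o)$ vanishes on the Lie algebra of the stabilizer, because a nilpotent element is orthogonal to its centralizer. It therefore defines an invariant one-form on the orbit, which up to sign is a primitive of the restriction of the symplectic form $\omega$.

By Luna's theorem, a saturated neighborhood of the orbit contracts equivariantly onto it. The relative Poincar\'e lemma extends this primitive to an invariant primitive $\vartheta$ of $\omega$. The moment map defined by $\vartheta$ agrees with $\mathsf m$ at $o$, hence everywhere. Its Liouville vector field $v$ is $K$-invariant and satisfies
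\[
 \mathcal L_v\omega=\omega,\qquad v(\mathsf m)=\mathsf m.
\]
Thus $v$ descends to $\cG^3$ and is tangent to $\{\gamma_3\gamma_2\gamma_1=1\}$. It moves each $\gamma_j$ by $\ell(\gamma_j)$, up to an equivariant conjugation. Subtracting a simultaneous conjugation, which has divergence zero, puts $v$ in the required form. This solves \eqref{eq:KV1}.

It suffices to check \eqref{eq:KV2} at irreducible local systems with regular semisimple boundary values $t_j\in\cT$. There the quotient of Haar measure on $\cG^2$ by $\cG$ is a constant multiple of
\[
 \omega^d\wedge\prod_{j=1}^3\mathsf w(t_j)\,dt_j,\qquad d=\tfrac12(\dim G-3r).
\]
Here $\mathsf w$ is the Weyl denominator, $dt_j$ is Haar measure, and $\omega$ is the form on the symplectic leaves. This is the volume formula of \cite[Section~4]{Wit91} and \cite{AMW02}, continued analytically from the compact form.

The field $v$ scales $\omega$ and induces the Euler field at $s_j$ on the $j$-th torus. Hence
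\[
 \dv v=d+3r+\sum_j(\ell,\nabla\log\mathsf w)(t_j).
\]
The radial part of the Laplacian gives $\nabla^2\widehat Q=r+2(\ell,\nabla\log\mathsf w)$, and \eqref{eq:KV2} follows.

Finally, \eqref{eq:KV1} is an inhomogeneous linear equation in finite modules over the $\fb$-adic completion of $\sR$. It is solvable in the completion at every maximal ideal, so it is solvable. Its solutions form a torsor under a finite module. By the Chinese remainder theorem, some solution agrees with the analytic ones to any prescribed order at the finitely many points of Lemma~\ref{lem:finite}. Then $\psi$ vanishes to high order at those points, so it is zero in the Artinian ring $\sR/(J+\fb^k)$.
\end{proof}

\subsection{The local Leibniz rule}

Let $\sN_M\subset\sA_2$ be the span of the classes $\sT_b*_j\zeta$ with $b\in\fm^M$, $\zeta\in\sA_2$ and $j=0,1,2$.

\begin{theorem}\label{thm:local}
Fix $M$. Let $Q\in\sO(\cG)^{\cG}$ be sufficiently close to $\widehat Q$ in the $\fm$-adic topology. Put
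\[
 \tau=\Lambda\cdot\sT_Q,\qquad\Xi=\tau*_0\mu-\tau*_1\mu-\tau*_2\mu.
\]
Then
\[
 \Xi+\tfrac12(\dim G)\,\delta\mu\ \in\ \delta^2\sA_2^{-1}+\sN_M.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:module}, the maps $\Phi$ and $\Psi$, taken modulo $\sN_M$, kill all multiples of $\fb^k$ for some $k$. Working modulo $\sN_M$, we may therefore apply them to $\fb$-adic series and replace $Q$ by $\widehat Q$.

Formula \eqref{eq:Lambda} gives
\[
 \tau*_j\mu=\Psi(\ell(\gamma_j))+\tfrac12\delta\,\Phi\bigl(\nabla^2\widehat Q(\gamma_j)\bigr),\qquad j=0,1,2.
\]
Take the $\fb$-adic solution of Proposition~\ref{prop:KV}. By \eqref{eq:KV1},
\[
 \ell(\gamma_0)-\ell(\gamma_1)-\ell(\gamma_2)=\zeta_1-\zeta_0-(1-\Ad\gamma_1^{-1})\ell(\gamma_2).
\]
Apply Lemma~\ref{lem:relations}. The term $\zeta_0$ contributes zero. So does the last term, because conjugation of $\gamma_1$ by an element independent of $\gamma_1$ preserves Haar measure. For the first term we have
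\[
 \dv[\gamma_1\zeta_1]=\dv v-\nabla^2\widehat Q(\gamma_1)-\nabla^2\widehat Q(\gamma_2).
\]
Therefore
\[
 \Xi=\delta\,\Phi\Bigl(-\dv v+\tfrac12\sum_{j=0}^2\nabla^2\widehat Q(\gamma_j)\Bigr)=-\tfrac12(\dim G)\,\delta\mu-\delta\,\Phi(\psi).
\]
Since $\psi\in J+\fb^k$, Proposition~\ref{prop:J} finishes the proof.
\end{proof}

\section{The multiplicative decomposition}

\subsection{Hecke operators on the elliptic locus}

Let $\pi:X\to B$ be as in Theorem~\ref{thm:B}, and put $A=\fh(X)$. We use the following standard facts; see \cite[Sections~II--III]{Fal93} and \cite[Sections~4 and~6]{Ngo10}.
\begin{itemize}
\item The stack $X$ is smooth and Deligne--Mumford, $\pi$ is proper with fibers of dimension $n$, and $\Theta$ is relatively ample.
\item The Picard stack $\mathcal P_a$ acts on the fiber over $a\in B$. Its component group is a quotient of the coinvariants of $X_*(T)$ under the monodromy of the cameral cover. Since $a$ is elliptic, this group is killed by $|W|$.
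\end{itemize}

Let a second copy of $\Gm$ scale $\varphi$, and let $\widetilde\sA_k$ be the corresponding $(\HH\times\Gm)$-equivariant groups. Let $u$ be the class of the line in which $\varphi(0)$ takes values. The subgroup $\HH$ is the kernel of the character $u-\delta$, so
\[
 \sA_k=\widetilde\sA_k/(u-\delta)\widetilde\sA_k.
\]
Over the $W$-cover of $S^{\rm rs}$, the roots of $\varphi(0)$ trivialize $u$. Restriction to this cover is therefore a map
\begin{equation}\label{eq:rs}
 \widetilde\sA_k\longrightarrow\bigl(\sO(\cT^k)\otimes\CC[\ft][\delta]\bigr)^W,\qquad u\longmapsto0.
\end{equation}
The target is the Chow group over $S^{\rm rs}$. It vanishes in negative degrees.

A point of $X\times\Sigma$ determines a Higgs bundle on a formal disc. Changes of coordinate and of trivialization preserve $\sZ_k$, and unipotent groups do not affect equivariant Chow groups. So classes in $\widetilde\sA_k$ pull back over $X\times\Sigma$. Gluing in the modifications $E_j$ maps the pullback of each bounded part of $\sZ_k$ properly to $X_B^{k+1}\times\Sigma$. We obtain maps
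\[
 \ev:\widetilde\sA_k^j\longrightarrow\Hom_{B\times\Sigma}(A^{\otimes k},A\langle j\rangle)\otimes\CC.
\]
They take substitution to composition and $\mu$ to the cup product. They take $\delta$ to $c_1(K_\Sigma)$ and $u-\delta$ to $[D]$.

Along $D$ the Higgs field is regular semisimple. Hence $\ev((u-\delta)\zeta)$ depends only on the image of $\zeta$ under \eqref{eq:rs}. In particular it vanishes if $\zeta$ has negative degree. It follows that $\ev(\sT_b)$ does not depend on the lift of $\sT_b$ to $\widetilde\sA_1^0$, and that it is multiplicative in $b$.

\begin{lemma}\label{lem:nilpotent}
Some power of $\fm$ is killed by $b\mapsto\ev(\sT_b)$.
\end{lemma}

\begin{proof}
It suffices to prove that $\ev(\sT_b)$ is nilpotent for each $b\in\fm$. Regard it as an $\fh(\Sigma)$-linear endomorphism of the constructible motive $A\otimes\fh(\Sigma)$ on $B$. By continuity, localization and noetherian induction \cite{CD19}, nilpotence can be checked at each geometric point $a$ of $B$.

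The augmentation ideal of $\fh(\Sigma)$ at any point is nilpotent, since $\operatorname{Sym}^{2g+1}\fh^1(\Sigma)=0$ and $\fh^2(\Sigma)$ has square zero. We may therefore restrict further to one point $q\in\Sigma$. Choose $q$ where $a$ is regular semisimple.

By Lemma~\ref{lem:rs}, the endomorphism is now $\sum_\lambda b_\lambda\mathsf t_\lambda$. Here $\mathsf t_\lambda$ is translation by a point of $\mathcal P_a$, depending multiplicatively on $\lambda$. Each $\mathsf t_{|W|\lambda}$ is translation by a point of the identity component.

Points of a connected commutative algebraic group act unipotently on motives. Indeed, the motive of the group is a finite sum of symmetric powers, compatibly with the Pontryagin product \cite{AEH15}. Since $b|_{\cT}$ lies in the ideal generated by the $t^{|W|\lambda}-1$, the lemma follows.
\end{proof}

Fix $M$ such that $\fm^{M-1}$ acts by zero. Fix a rational class function $Q$ sufficiently close to $\widehat Q$. Define
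\[
 f=\int_\Sigma\ev(\sT_Q):A\longrightarrow A\langle-1\rangle.
\]
This morphism has rational coefficients. Let $e:A\to A\langle1\rangle$ be cup product with $\Theta$, and put $h=[e,f]+n$, as in \eqref{eq:h}.

\begin{proposition}\label{prop:derivation}
The endomorphism $h$ is a derivation of $A$.
\end{proposition}

\begin{proof}
Lift $\sT_Q$ to $\widetilde\sA_1$, and form $\tau$ and $\Xi$ from this lift. Since $\Lambda=\Theta(E')-\Theta(E)$, we have $\int_\Sigma\ev(\tau)=[f,e]$. Theorem~\ref{thm:local} gives
\begin{equation}\label{eq:lifted}
 \Xi+\tfrac12(\dim G)\,\delta\mu=\delta^2\zeta'+\zeta''+(u-\delta)\zeta.
\end{equation}
Here $\zeta'$ has degree $-1$ and $\zeta$ has degree $0$. The class $\zeta''$ is a sum of substitutions involving lifts of $\sT_b$ with $b\in\fm^M$.

We compute the image of $\zeta$ under \eqref{eq:rs}. We work modulo the ideal generated by $b(t_1)$, $b(t_2)$ and $b(t_1t_2)$ for $b\in\fm^{M-1}$. The class $\zeta'$ maps to zero. So does $\zeta''$, since substitution into a class of degree one, or of such a class, involves at most one derivative of $b$.

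By \eqref{eq:weight} and Lemma~\ref{lem:rs}, $\tau$ maps to $\pm(\ell(t),x)+\frac12r\delta$. Moreover $\ell(t_1t_2)=\ell(t_1)+\ell(t_2)$ on the torus. Thus $\Xi$ maps to $-\frac12r\delta$, and the left side of \eqref{eq:lifted} maps to $\nu\delta$. Since $u$ maps to zero, $\zeta$ maps to $-\nu$.

The ideal that we discarded evaluates to zero along $D$, by the choice of $M$. Also $\ev(\delta^2\zeta')=0$ because $\Sigma$ is a curve, and $\ev(\zeta'')=0$. Hence \eqref{eq:lifted} gives
\[
 \int_\Sigma\ev(\Xi)=-\bigl((g-1)\dim G+\nu\deg D\bigr)\mu=-n\mu.
\]
This says that $[f,e]-n=-h$ is a derivation.
\end{proof}

\subsection{The Lefschetz triple}

\begin{lemma}\label{lem:theta}
We have $[h,e]=2e$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:derivation}, it suffices to prove $h(\Theta)=2\Theta$. From $h(1)=0$ we obtain $f(\Theta)=n$, and so $h(\Theta)=2n\Theta-f(\Theta^2)$.

To compute $f(\Theta^2)$, expand $(\Theta+\Lambda)^2$. The pushforward of $\Lambda^k\sT_Q$ to $S$ is an element of degree $k$ in $\CC[\ft]^W[u,\delta]$. For $k\leq1$ it involves only $u$ and $\delta$, since $G$ is semisimple. For $k=2$, Lemma~\ref{lem:rs} shows that it equals
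\[
 \sum_\lambda Q_\lambda(\lambda,x)^2=(x,x)
\]
up to a quadratic form in $u$ and $\delta$. The class $(x,x)$ is a multiple of $\operatorname{ch}_2(\ad E)$. By Grothendieck--Riemann--Roch, the integral of $\operatorname{ch}_2(\ad E)$ over $\Sigma$ is $-\Theta$. Therefore $h(\Theta)=c\Theta$ for some constant $c$.

Now $h(\Theta^k)=ck\Theta^k$, so $f(\Theta^{k+1})=\Theta f(\Theta^k)+(n-ck)\Theta^k$. Summing gives
\[
 f(\Theta^{n+1})=n(n+1)\bigl(1-\tfrac c2\bigr)\Theta^n.
\]
In the cohomology of a fiber we have $\Theta^{n+1}=0$ and $\Theta^n\neq0$. Hence $c=2$.
\end{proof}

\begin{theorem}\label{thm:elliptic}
The endomorphism $h$ is diagonalizable with eigenvalues in $\{0,\dots,2n\}$. Its eigenspaces form a multiplicative Beauville decomposition of $\fh(X)$ with Lefschetz class $\Theta$. The same holds after any base change for which the base and the total space remain smooth.
\end{theorem}

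\begin{proof}
Put $H=[e,f]=h-n$. We apply Morozov's argument in the graded algebra $\bigoplus_j\Hom(A,A\langle j\rangle)$, in which $e$ is nilpotent.

In any representation of the relations $[H,e]=2e$ and $[e,f]=H$, we have
\[
 [e^{k+1},f]=(k+1)e^k(H+k).
\]
So $H-k$ maps $\ker e\cap\operatorname{im}e^k$ into $\ker e\cap\operatorname{im}e^{k+1}$. When $e$ is nilpotent, it follows that $H$ satisfies a polynomial equation, and that its eigenvalues on $\ker e$ are nonnegative integers.

In particular, $\ad H+2$ is invertible on $\ker(\ad e)$. This kernel contains $[H,f]+2f$. Put
\[
 f'=f-(\ad H+2)^{-1}([H,f]+2f).
\]
Then $(e,H,f')$ is an $\mathfrak{sl}_2$-triple, and $f'$ has degree $-1$. Since $\dim X_B^2=\dim X+n$, we have $(f')^{n+1}=0$. The triple thus generates a finite-dimensional quotient of $U(\mathfrak{sl}_2)$, with weights in $[-n,n]$.

This gives the eigenspace decomposition and property (c) of Definition~\ref{def}. Property (b) is Proposition~\ref{prop:derivation}.

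For (a), consider the action of the triple on $\bigoplus_i{}^p\mathcal H^{i+\dim B}(R\pi_*\Q)$. Let $H_0$ act on the $i$-th summand by $i-n$. Relative hard Lefschetz shows that $(e,H_0)$ also extends to an $\mathfrak{sl}_2$-triple. The operator $H$ has degree zero, so it commutes with $H_0$. Two commuting neutral elements for the same $e$ coincide, so $H=H_0$. Hence the realization of $\fh_i$ is concentrated in perverse degree $i+\dim B$, which proves (a).

All the identities are preserved by base change. The argument for (a) needs only that the total space be smooth.
\end{proof}

\subsection{Specialization to arbitrary residues}

Let $D$ be reduced and nonempty. Fix weights for which semistability equals stability. The stack of stable parabolic Higgs bundles with varying residue eigenvalues is Deligne--Mumford, and it is proper over the Hitchin base with ordered eigenvalues; see \cite[Section~V]{Fal93} and \cite{KSZ,Su26}. It is smooth over $\ft^D$. Indeed, by Serre duality the relative obstruction space is dual to the space of infinitesimal automorphisms, which is zero.

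\begin{theorem}\label{thm:parabolic}
For every $\lambda\in\ft^D$, the motive $\fh(M_\lambda)$ over $B_\lambda$ has a multiplicative Beauville decomposition with Lefschetz class $\Theta$.
\end{theorem}

\begin{proof}
Call $\lambda'\in\ft^D$ \emph{general} if each $\lambda_p'$ is regular and
\[
 \sum_{p\in D}\langle\varpi,w_p\lambda'_p\rangle\neq0
\]
for every fundamental weight $\varpi$ and every $(w_p)\in W^D$.

For general $\lambda'$, every point of $B_{\lambda'}$ is elliptic. Otherwise the cameral monodromy would fix a nonzero weight, and hence a Weyl conjugate of a fundamental weight. Pairing that weight with the Higgs field would give a logarithmic one-form whose residues do not sum to zero.

Stability is therefore automatic for general $\lambda'$, and the flags are determined by the residues. So $M_{\lambda'}=X\times_BB_{\lambda'}$.

Choose a line $\A^1\subset\ft^D$ with origin $\lambda$ whose general points form a dense open subset $U$. Let $\mathcal M\to\mathcal B\to\A^1$ be the family of Hitchin systems over it. Theorem~\ref{thm:elliptic} gives an $\mathfrak{sl}_2$-triple $(e,h-n,f')$ over $U$, in which $h$ is a derivation and $(f')^{n+1}=0$.

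Extend $f'$ to a class on $\mathcal M\times_{\mathcal B}\mathcal M$, and extend $h$ as $[e,f']+n$. All the relations just listed now hold up to cycles supported over the finite set $\A^1\setminus U$. Gysin restriction to the origin kills these cycles, because the normal bundle is trivial. It also preserves composition and the small diagonal. Thus the relations hold on $\fh(M_\lambda)$, and the eigenspaces of $h$ satisfy (b) and (c).

Finally, $\mathcal M$ is smooth over $\A^1$ and proper over $\mathcal B$. So $R\pi_{\lambda*}\Q$ is the nearby cycle complex of the direct image over $U$, compatibly with $h$. Nearby cycles are exact for the perverse $t$-structure, up to the shift by the dimension of $\A^1$. Property (a) therefore passes from $U$ to the origin.
\end{proof}

\end{document}
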